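\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\mt}{\mathtt}
\newcommand{\gp}[1]{\langle #1\rangle}

\begin{document}

\title{Automaticity is undecidable for CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm can decide whether the fundamental group of a
compact non-positively curved 3-complex is automatic. It follows that no
recursively enumerable list of obstructions accounts for all the CAT(0)
groups which fail to be automatic.
\end{abstract}

\maketitle

\section{Introduction}
In this article we ask which CAT(0) groups are automatic. The question
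whether all of them are is an old one, and it motivated Elder's study of
geodesics in HNN extensions of $\Z^2$ \cite{Elder}. Positive results are
surveyed in \cite{FHT}. Leary and Minasyan \cite{LM} found CAT(0) groups which
are not biautomatic. One might still hope for a criterion, in terms of flats,
angles or forbidden subgroups, which picks out the automatic CAT(0) groups. We
show that there is no effective criterion.

\begin{thm}\label{main}
There is an algorithm which turns a two-counter machine $\M$ into a compact,
connected, non-positively curved, piecewise Euclidean 3-complex $K_\M$ such
that
\begin{enumerate}
\item if $\M$ rejects then $\pi_1K_\M$ is automatic;
\item if $\M$ accepts then $\pi_1K_\M$ is not automatic.
\end{enumerate}
\end{thm}

In particular some CAT(0) groups are not automatic. Moreover automaticity is
undecidable for CAT(0) groups, even when the non-positively curved complex is
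part of the input (Corollary \ref{undec}), and every sound recursively
enumerable system of obstructions misses some non-automatic CAT(0) group
(Corollary \ref{indep}). For arbitrary finite presentations undecidability
follows from the Adian--Rabin theorem, but that argument uses groups with
unsolvable word problem. Bridson and Wilton \cite{BW} showed that some other
properties, such as largeness, are undecidable in non-positive curvature.

After the preliminaries we build a 2-complex in which $\M$ is run by sliding a
closed geodesic through flat strips (Theorem \ref{machine}). Computation in
such complexes goes back to the tilings of Kari and Papasoglu \cite{KP}; our
mechanism is a different one. We then cross with a circle and form an HNN
extension. If $\M$ rejects we write down an automatic structure (Theorem
\ref{auto}), using coset normal forms in the spirit of \cite{BGSS,HHRS}. If
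$\M$ accepts then a copy of $\Z^2$ is commensurated by an irrational rotation.
This is the obstruction which Leary and Minasyan used against biautomaticity.
We show that in our setting it also rules out automaticity (Theorem
\ref{nonauto}).

We do not settle whether biautomaticity is decidable for CAT(0) groups, nor
what happens in dimension 2.

\section{Preliminaries: Automatic Groups}
Let $X$ be a finite alphabet whose letters represent monoid generators of a
group $G$. We allow letters representing the identity. A word $w$ has length
$|w|$ and value $\overline w$. We write $w(t)$ for the value of its prefix of
length $t$, with $w(t)=\overline w$ when $t\geq|w|$. Two paths {\em $k$-fellow
travel} if they are within distance $k$ at every time $t$.

\begin{defn}[Automatic, biautomatic]
A regular language $L\subset X^*$ mapping onto $G$ is an {\em automatic
structure} if for some $k$ any two of its paths which start at $1$ and end at
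most $1$ apart $k$-fellow travel. It is {\em biautomatic} if this remains true
when the paths are allowed to start at adjacent vertices.
\end{defn}

We may always assume that each $g\in G$ has a unique representative $w_g\in
L$. We then have the following standard facts \cite[Chapters 1--3]{Epstein}.

\begin{itemize}
\item[(A1)] The paths $w_g$ are uniform quasi-geodesics, and $g\mapsto|w_g|$
is Lipschitz.
\item[(A2)] For fixed $h$ the relation $\{(w_g,w_{gh})\}$ is regular, that is,
accepted by a synchronous automaton reading padded pairs. If $L$ is
biautomatic then so is $\{(w_g,w_{hg})\}$. Regular relations are closed under
first-order definitions.
\item[(A3)] Call a translate of a subpath of some $w_g$ an {\em $L$-path}. If
$L$ is biautomatic, then two $L$-paths whose corresponding endpoints are
within distance $r$ fellow travel and have nearly equal lengths, with
constants depending only on $r$.
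\end{itemize}
For (A3), note that a subword of a word in $L$ can be completed to a word in
$L$ by adding boundedly many letters at each end. A set $S\subset G$ is {\em
rational} if $\{w_g: g\in S\}$ is regular.

\section{Preliminaries: Curvature and machines}
Our reference for CAT(0) spaces is \cite{BH}. A finite piecewise Euclidean
2-complex is non-positively curved when every circuit in every link has length
at least $2\pi$. A subgraph is locally convex when its directions at each
point are pairwise at least $\pi$ apart in the link. In a CAT(0) space two
parallel lines bound a unique flat strip, and two flat strips on the same line
which share a point off that line share an initial substrip.

\begin{thm}[Gersten--Short \cite{GS}; see also \cite{FHT}]\label{gs}
A finite non-positively curved 2-complex of type $G_2$, that is, one made from
congruent triangles with angles $\pi/2,\pi/3,\pi/6$, has biautomatic
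fundamental group.
\end{thm}

\begin{thm}[Bestvina--Fujiwara \cite{BF}]\label{bf}
Let $Z$ be an axis of a hyperbolic isometry of a proper CAT(0) space. If $Z$
bounds no flat half-plane, then the projections to $Z$ of the balls disjoint
from $Z$ have uniformly bounded diameter.
\end{thm}

\begin{defn}[Two-counter machine]
A {\em two-counter machine} has finitely many states, including a start state
$s_0$ and halting states $\mt{yes}$ and $\mt{no}$. Each non-halting state
carries one instruction, concerning one of two counters. It is either ``add
$1$ and go to $s'$'', or ``if the counter is positive subtract $1$ and go to
$s'$, otherwise go to $s''$''. The machine {\em accepts} or {\em rejects} if,
started at $s_0$ with both counters zero, it reaches $\mt{yes}$ or $\mt{no}$
respectively.
\end{defn}

These machines simulate Turing machines \cite[Chapter 14]{Minsky}. So by the
existence of recursively inseparable sets \cite[Chapter 7]{Rogers}, no
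recursive set of machines contains all those that reject and none that accept.
After adding unreachable states we may assume that the flow chart of $\M$ is
connected as an undirected graph.

\section{Complexes of tori}
We need a compact complex which contains rescaled copies of a given complex at
infinitely many scales. The following construction is a variant of the level
sets of Bestvina and Brady \cite{BB}.

\begin{defn}[Envelope]
Let $Z$ be a finite complex of Euclidean simplices of dimension at most 2, and
let $N,c$ be positive integers with $N\nmid c$. For a simplex $\sigma$ with
vertices $p_0,\dots,p_m$ put
$$T_\sigma=\Big\{(t_0,\dots,t_m)\in(\R/N\Z)^{m+1}:\ \sum t_j=c\Big\},$$
with the flat metric in which a tangent vector $(a_j)$ has length $|\sum
a_jp_j|$. The torus of a face embeds in $T_\sigma$ by setting the missing
coordinates to zero. Gluing the $T_\sigma$ as the simplices are glued in $Z$
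gives the {\em envelope} $E(Z;N,c)$.
\end{defn}

So an edge becomes a circle with two marked points, which we still call
vertices. A triangle becomes a torus containing three such circles, any two of
which meet only at their common vertex. For a positive integer $k\equiv c\pmod
N$, multiplying barycentric coordinates by $k$ gives a map
$$f_k:Z\to E(Z;N,c)$$
which locally stretches each simplex by the factor $k$.

\begin{lem}\label{envelope}
Suppose $Z$ is non-positively curved and has no obtuse angles. Then
$E(Z;N,c)$ is non-positively curved, and the envelope of a locally convex
subgraph is locally convex.
\end{lem}

\begin{proof}
Away from the vertices each link consists of two points joined by arcs of
length $\pi$. At a vertex, each edge direction $e$ of $Z$ gives two directions
$e^+,e^-$, where $e^+$ is the image of $e$ under $f_k$. An arc of length
$\alpha$ from $e$ to $e'$ gives arcs $e^+e'^+$ and $e^-e'^-$ of length
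$\alpha$, and arcs $e^+e'^-$ and $e^-e'^+$ of length $\pi-\alpha\geq\alpha$.
So forgetting signs does not increase length.

A path from $e^+$ to $e^-$ contains a sign-changing arc, of length
$\pi-\alpha$ say. Its projection is closed, so it either uses the
corresponding arc a second time or contains a circuit. Hence
\begin{equation}\label{link}
\begin{gathered}
\text{a path from $e^+$ to $e^-$ has length at least $\pi$,}\\
\text{with equality only if it is a half-turn in a single torus.}
\end{gathered}
\end{equation}
A circuit in the link either projects without backtracking, or passes through
both $e^+$ and $e^-$ for some $e$. Either way it has length at least $2\pi$.
The claim about subgraphs follows from the projection and (\ref{link}).
\end{proof}

We apply this to three triangulated rectangles. Write $(a,b)$ for
$a+b\sqrt{-3}\in\C$.
\begin{itemize}
\item $Q_{1,1}$ has opposite corners $(0,0),(1,1)$, and is cut by a diagonal.
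\item $Q_{1,2}$ has opposite corners $(0,0),(2,1)$. Join $(1,1)$ to $(0,0)$
and $(2,0)$.
\item $Q_{3,4}$ has opposite corners $(0,0),(12,2)$. Join $(4,0)$ to $(6,2)$,
join $(3,1)$ to each of $(0,0),(4,0),(6,2),(3,2),(0,2)$, and reflect in the
vertical axis of the rectangle.
\end{itemize}
Every triangle is equilateral or has angles $\pi/2,\pi/3,\pi/6$. The rectangle
$Q_{a,b}$ has $a$ equal edges along the bottom, $b$ equal edges along the top,
and one edge on each vertical side.

A {\em layer} is a row of rescaled copies of one of these rectangles. A layer
of $Q_{1,2}$ halves the length of the horizontal edges. Two such layers
followed by an upside-down layer of $Q_{3,4}$ divide it by three. So for each
$p=2^a3^b$ we can stack layers to get a rectangle $Q_p$ whose bottom is one
edge of length $p$ and whose top consists of $p$ unit edges. We take
$Q_1=Q_{1,1}$. All vertices of $Q_p$ lie in $\frac14\Z[\sqrt{-3}]$, and the
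direction of every edge is a multiple of $\pi/6$.

\begin{defn}[Piece]
Let $R$ be a finite directed graph. Take a copy of $Q_p$ for each edge of $R$
and glue them along vertical sides, to get a complex $Z(R,p)$ which is
isometric to the product of $R$, with edges of length $p$, and an interval. A
{\em piece} is an envelope $E(Z(R,p);30,c)$ with $c\equiv1\pmod5$. Its {\em
bottom} and {\em top} are the envelopes of the two boundary graphs of
$Z(R,p)$.
\end{defn}

By Lemma \ref{envelope} a piece is non-positively curved, and its bottom and
top are disjoint locally convex graphs.

\section{Moves}
A {\em configuration} is a triple $(s,n,x)$, where $s$ is a state and $n,x$
have the form $16^a81^b$ with $a,b\geq0$. Note that $n\equiv x\equiv1\pmod5$.
We use four kinds of {\em move}, where $p$ is $16$ or $81$.

\smallskip
$\mt I$: $(s,n,px)\to(s',pn,x)$.

$\mt D$: $(s,pn,x)\to(s',n,px)$.

$\mt T$: $(s,n,x)\to(s',n,x)$, provided $(n,x)$ lies in a prescribed set of
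classes modulo $30$.

$\mt G$: $(s,1,x)\to(s',1,1296x)$.
\smallskip

The conditions $p\nmid n$ and $p\nmid x$ are allowed in $\mt T$, since for our
numbers they are conditions modulo $2$ or $3$.

Following Minsky we store the counters of $\M$ as the exponents in $n$. The
number $x$ measures the room that remains. Add three states $r_1,r_2,r_3$. An
instruction to add $1$ becomes a rule of kind $\mt I$, with a rule $\mt T$
leading to $r_1$ when $p\nmid x$. An instruction to subtract $1$ becomes a
rule $\mt D$, with a rule $\mt T$ for the case $p\nmid n$. At $r_1$ we apply
$\mt D$ with $p=16$ as long as possible and then pass to $r_2$ by $\mt T$. At
$r_2$ we do the same with $p=81$ and pass to $r_3$. From $r_3$ a rule $\mt G$
leads to $s_0$.

Each configuration now has at most one outgoing move. The product $nx$ is
changed only by $\mt G$. Starting from $(s_0,1,1296^k)$ the moves simulate
$\M$ until a counter would exceed $k$, and then lead to $(s_0,1,1296^{k+1})$.
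So if $\M$ halts, the moves starting from $\kappa_0=(s_0,1,1)$ reach the same
halting state.

We now turn configurations into loops. Let $V$ be the directed cycle $\Z/5$,
with unit edges, in which the vertices $0$ and $1$ are identified. Let $v_n$
be the closed path which runs $n$ steps round the cycle from $0$. For each
state $s$ take a copy $W_s$ of the graph $W=E(V;5,1)$, and let
$\lambda(s,n,x)$ be the immersed loop $f_x(v_n)$ in $W_s$.

Let $c,d$ range over $\{1,6,11,16,21,26\}$, and let $V_d$ be the directed
cycle $\Z/30$ with $0$ and $d$ identified. Each rule from $s$ to $s'$
contributes pieces as follows.

\smallskip
\begin{center}
\begin{tabular}{llcc}
 & pieces & bottom to & top to\\ \hline
$\mt I$ & $E(Z(V_d,p);30,c)$, all $d,c$ & $W_s$ & $W_{s'}$\\
$\mt D$ & $E(Z(V_d,p);30,c)$, all $d,c$ & $W_{s'}$ & $W_s$\\
$\mt T$ & $E(Z(V_d,1);30,c)$, prescribed $(d,c)$ & $W_s$ & $W_{s'}$\\
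$\mt G$ & $E(Z(O,1296);30,c)$, all $c$ & $W_{s'}$ & $W_s$
\end{tabular}
\end{center}
\smallskip

\noindent Here $O$ is a circle with one edge. To specify the gluing we first
immerse each boundary graph $R'$ in $V$. The bottom of $Z(V_d,p)$ is $V_d$,
its top is the cycle $\Z/30p$ with $0$ and $pd$ identified, and both are
reduced modulo $5$. For $\mt G$ every edge is sent to the loop $v_1$. The
edges of $R'$ have a common length $l\equiv1\pmod5$, and multiplying
coordinates by $l$ gives a locally isometric immersion $E(R';30,c)\to W$. We
glue along these immersions.

Finally take two copies of the resulting complex, identify their two copies of
$W_{\mt{yes}}$, and call the result $Y$. It is compact and connected. Let
$\ell_+,\ell_-$ be the two copies of $\lambda(\kappa_0)$. They are embedded
loops of length $1$. We call their lifts to the universal cover $\tilde Y$
{\em special lines}.

\begin{lem}\label{biaut}
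$Y$ is non-positively curved, each $W_s$ is locally convex, and
$\Gamma=\pi_1Y$ is biautomatic.
\end{lem}

\begin{proof}
At a point of $W_s$ the link is made by attaching links from the pieces to the
finite set of directions in $W_s$. Each is attached injectively, along points
which are pairwise at least $\pi$ apart. This proves the first two claims.

Tile $\C$ by the barycentric subdivision of the equilateral triangulation with
vertex set $\frac14\Z[e^{\pi i/3}]$. This tiling contains every line through a
lattice point whose direction is a multiple of $\pi/6$. The map
$(t_j)\mapsto\sum t_jp_j$ identifies each 2-torus $T_\sigma$ with the quotient
of $\C$ by a sublattice. Its vertices come from lattice points and its circles
from lines of the tiling. So the tilings descend to the tori and agree along
the gluings, and Theorem \ref{gs} applies.
\end{proof}

A lift of $\lambda(\kappa)$ to $\tilde Y$ is a geodesic line, which we say has
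{\em type} $\kappa$.

\begin{defn}[Standard strip]
A bi-infinite directed path in $R$ sweeps out a strip in $Z(R,p)$. A lift to
$\tilde Y$ of its image under some $f_k$ is a {\em standard strip}.
\end{defn}

The map from the rescaled strip to $Y$ immerses links, so it is a local
isometry. Hence a standard strip is a flat strip in $\tilde Y$.

\begin{lem}\label{lifts}
On a line of type $\kappa$ there is one standard strip for each move into or
out of $\kappa$, except that a move $\mt G$ out of $\kappa$ gives $1296$
strips. The other side of such a strip has as its type the other end of the
move. These strips account for all lifts of the line to the top or bottom of a
piece.
\end{lem}

\begin{proof}
Let $\kappa=(s,n,x)$, and consider a lift of the line to $E(R';30,c)$. The
line is made of arcs of length $x$, each running round one circle. At a
junction of two arcs its directions are $e^+$ and $e'^+$ with $e\neq e'$, so
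the lift must be at a vertex there. Each lifted arc therefore runs from the
initial to the terminal marked point of a circle. So we need $x=lk$ with
$k\equiv c\pmod{30}$. In that case the lifts are the images under $f_k$ of the
lifts to $R'$ of the periodic path $v_n$.

The same reasoning applies to $v_n$, whose jumps from $1$ to $0$ can only lift
to the identified vertex. It has one lift to $V_d$ if $n\equiv d\pmod{30}$,
one lift to the top of $Z(V_d,p)$ if $n\equiv pd\pmod{30p}$, and none
otherwise. For $\mt G$ it lifts only if $n=1$, once to the bottom and $1296$
times to the top. Comparing this with the list of moves gives the result.
\end{proof}

Lines in $W_{\mt{yes}}$ of course meet the moves of both copies of the
machine.

\begin{lem}\label{strips}
A flat strip on a line of type $\kappa$ is a succession of standard strips,
the last of which may be incomplete.
\end{lem}

\begin{proof}
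At each point of the line the strip gives a path of length $\pi$ in the link.
It cannot pass through a third direction of $W_s$, so it lies in the link of
one point of one piece. Thus the strip selects a lift of the line to that
piece, and by Lemma \ref{lifts} this lift bounds a standard strip $\Sigma$. It
is enough to show that a flat strip in the piece, on any horizontal line of
$\Sigma$, begins with a substrip of $\Sigma$. The given strip must then follow
$\Sigma$ to its other side, where we repeat the argument.

Suppose first that the line is interior to a layer. We claim that it contains
a point of some 2-torus lying on none of the three circles. A layer of
$Q_{3,4}$ has a triangle of full height with no horizontal side, which gives
such a point. The other layers have two triangles of full height pointing in
opposite directions. Along the line their apex coordinates are constants with
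sum $k\not\equiv0\pmod{30}$, so one is non-zero, and the claim follows. Near
such a point $Y$ is a surface, so the strip overlaps $\Sigma$.

Now suppose that the line bounds a layer, and consider its arc over one edge
$e$. By (\ref{link}) the strip lies, along this whole arc, on one side of the
circle in one torus $T_\sigma$. Suppose this is not the side used by $\Sigma$.
Choose an end of $e$ at which $\sigma$ has an acute angle $\alpha$, and let
$e'$ be the next edge of the line. At this vertex the strip gives a path of
length $\pi$ from $e^+$ to $e'^+$, which begins with an arc of length
$\pi-\alpha>\alpha$. Forgetting signs gives a path from $e$ to $e'$ of length
less than $\pi$. This is impossible, as horizontal graphs are locally convex
in $Z(R,p)$.
\end{proof}

\begin{thm}\label{machine}
If $\M$ accepts then $\ell_+^m$ and $\ell_-^m$ are freely homotopic for some
$m>0$. If $\M$ rejects then no special line bounds a flat half-plane, and no
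two special lines are parallel.
\end{thm}

\begin{proof}
A move $\kappa\to\kappa'$ gives a free homotopy from a positive power of
$\lambda(\kappa)$ to $\lambda(\kappa')$. So if $\M$ accepts, the same power of
$\ell_+$ and $\ell_-$ is homotopic to the same loop in $W_{\mt{yes}}$.

Suppose $\M$ rejects. Consider the graph whose vertices are configurations and
whose edges are moves, and let $\mathcal K$ be the component of $\kappa_0$. It
contains a configuration with state $\mt{no}$. Since outgoing moves are
unique, $\mathcal K$ is a tree in which every vertex leads to that
configuration. So $\mathcal K$ avoids the state $\mt{yes}$, and it is finite
because $nx$ never decreases. On $\mathcal K$ the product $nx$ is a power of
$1296$, and the only move from level $1296^k$ to level $1296^{k+1}$ starts at
$(r_3,1,1296^k)$. Hence an embedded path from $\kappa_0$ crosses moves $\mt G$
only forwards.

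By Lemma \ref{strips} a flat strip on a special line gives a path in
$\mathcal K$ from $\kappa_0$. By Lemma \ref{lifts} this path can backtrack
only just after crossing a move $\mt G$ backwards. So it has no first
backtrack, and it is embedded. The strip therefore has bounded width and never
reaches another line of type $\kappa_0$. Its far side is thus a line of
another type, or is interior to a standard strip and so does not lie over any
$W_s$. In neither case is it special.
\end{proof}

\section{An HNN extension}\label{hnn}
Let $c_+\in\Gamma$ be represented by $\ell_+$, and $c_-$ by the {\em reverse}
of $\ell_-$. Put $H=\Gamma\times\gp z$. Identify each of the groups
$\gp{z,c_\pm}$ with $\Z[i]$ by $z\mapsto1$ and $c_\pm\mapsto i$, and let
$B_\pm$ be the subgroup corresponding to $(3+2i)\Z[i]$. It has index $13$,
with coset representatives $1,z,\dots,z^{12}$. The reflection
$$\varphi(b)=\tfrac{5+12i}{13}\,\overline b$$
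of $\C$ fixes $3+2i$, so it preserves this lattice. It exchanges $13$ and
$5+12i$. We regard $\varphi$ as a map from $B_+$ to $B_-$, and also as its
inverse, and define
$$G_\M=\gp{H,t\mid t^{-1}bt=\varphi(b)\ \ \forall b\in B_+}.$$

This is the fundamental group of the complex $K_\M$ obtained from
$Y\times\R/\Z$ by attaching $\big(\C/(3+2i)\Z[i]\big)\times[0,1]$, its two
ends covering the tori $\ell_\pm\times\R/\Z$. The attaching maps are local
isometries, so $K_\M$ is non-positively curved \cite[II.11.13]{BH}. Every step
in the construction of $K_\M$ is effective.

\section{Automatic structures}
Throughout this section $\M$ rejects. Fix a biautomatic structure $L$ with
uniqueness on $\Gamma$. We map the Cayley graph of $\Gamma$ to $\tilde Y$ by
an equivariant Lipschitz quasi-isometry, and measure distances there. The {\em
special cosets} $\gamma\gp{c_\pm}$ correspond bijectively to the special
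lines, and lie uniformly close to them. We use one letter for a coset and its
line.

By Theorems \ref{bf} and \ref{machine} there is a constant $C$ such that, for
every special line $Z$,
\begin{equation}\label{contract}
\begin{gathered}
\text{a path of length $l$ at distance at least $r\geq1$ from $Z$}\\
\text{projects to a subset of $Z$ of diameter at most $C(1+l/r)$.}
\end{gathered}
\end{equation}
Fix $D$ large. We have three consequences.
\begin{itemize}
\item[(M1)] An $L$-path which starts in the neighborhood $N_D(Z)$, and has no
later vertex there, moves away from $Z$ at a uniform linear rate, up to an
additive constant.
\item[(M2)] An $L$-path with both ends in $N_r(Z)$ lies in $N_{r'}(Z)$, where
$r'$ depends only on $r$.
\item[(M3)] If $Z\neq Z'$ then the diameter of $N_r(Z)\cap N_r(Z')$ is bounded
in terms of $r$.
\end{itemize}
The first two follow on comparing (\ref{contract}) with (A1). For the third,
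there are finitely many orbits of pairs of special lines within distance $2r$.
An unbounded intersection would force their stabilizers to meet non-trivially,
and then the lines would be parallel.

\begin{defn}[Exit]
The {\em exit} of an $L$-path starting in a special coset $Z$ is its last
vertex in $N_D(Z)$. For $y\in\Gamma$ let $\Pi_Z(y)$ be the set of exits of the
paths $x\,w_{x^{-1}y}$, where $x\in Z$. For $S\subset\Gamma$ let
$\Pi_Z(S)=\bigcup_{y\in S}\Pi_Z(y)$.
\end{defn}

\begin{lem}\label{exits}
The diameter of $\Pi_Z(S)$ is uniformly bounded when $S$ is a pair of adjacent
vertices, and also when $S$ is a special coset other than $Z$.
\end{lem}

\begin{proof}
By (M1), fellow traveling $L$-paths have nearby exits. So for the first claim
it is enough to bound $\Pi_Z(y)$, and this set is a coarsely connected subset
of $N_D(Z)$. If two of its points are at distance $R\geq1$, they are joined by
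a chain of $O(R)$ exits with bounded gaps. By (A3) the terminal subpaths from
consecutive exits in the chain to $y$ fellow travel.

Fix a large time $t$. If one of these subpaths is shorter than $t$ then $y$ is
near $Z$, so by (M1) all of them are short and $R$ is bounded. Otherwise their
points at time $t$ lie on a path of length at most $C_1R$, at distance at
least $t/C_1-C_1$ from $Z$, whose projection has diameter at least $R-C_1t$.
Here $C_1$ does not depend on $t$. For large $t$, (\ref{contract}) then bounds
$R$.

Now let $Z'\neq Z$ be special and fix $x\in\Gamma$. Apply the first claim to
the reversed paths. It shows that the paths $x\,w_{x^{-1}y}$ with $y\in Z'$
first meet $N_D(Z')$ uniformly close to a single point $p$. By (A3) and (M2),
\begin{equation}\label{enter}
\text{they fellow travel until they are near $p$, and then stay near $Z'$.}
\end{equation}
Take $x\in Z$. If $p$ is far from $Z$ then by (M2) all the exits occur on the
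fellow traveling parts, so they are close together. Otherwise by (M1) each
exit occurs after, or shortly before, the passage near $p$. Then all the exits
are near both $Z$ and $Z'$, and (M3) applies.
\end{proof}

For signs $\alpha,\beta$ let $\Gamma_{\alpha\beta}$ be $\Gamma$ if
$\alpha\neq\beta$, and $\Gamma\setminus\gp{c_\alpha}$ if $\alpha=\beta$.

\begin{lem}\label{transversal}
There is a rational set $S_{\alpha\beta}$ of representatives for the right
cosets of $Z=\gp{c_\alpha}$ in $\Gamma_{\alpha\beta}$, such that
$S_{\alpha\beta}c_\beta=S_{\alpha\beta}$ and $\Pi_Z(S_{\alpha\beta})$ is
bounded.
\end{lem}

\begin{proof}
The relation $y\gp{c_\beta}=y'\gp{c_\beta}$ is regular, by (\ref{enter}) with
$x=1$. Indeed an automaton can track the word difference up to a guessed time,
and then guess a vertex $g$ near both paths. From then on it tracks the cosets
$\gp{c_\beta}g^{-1}w_y(t)$ and $\gp{c_\beta}g^{-1}w_{y'}(t)$ within a fixed
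finite set, and accepts if both end at the trivial coset. In particular
$\Gamma_{\alpha\beta}$ is rational.

Let $D'$ be given by (M2) for $r=D$. Let $F$ be the rational set of $y$ such
that $w_y$ has fewer than $T$ letters, or leaves $N_{D'}(Z)$ within $T$
letters. The exit of such a word occurs by time $T$, so $\Pi_Z(F)$ is bounded.
Every right coset of $Z$ contains an element $y$ with $\Pi_Z(y)$ uniformly
near $1$. So by (M1) we can choose $T$ such that $F$ meets every right coset.

Let $F'$ be the union of the cosets $y\gp{c_\beta}\subset\Gamma_{\alpha\beta}$
which meet $F$. It is rational, and $\Pi_Z(F')$ is bounded by Lemma
\ref{exits}. Since $\Pi_Z$ is $Z$-equivariant, $c_\alpha^kF'$ meets $F'$ for
only finitely many $k$. It follows that $Z$ acts freely on the cosets
$y\gp{c_\beta}\subset\Gamma_{\alpha\beta}$, and each orbit has a finite
non-empty set of members inside $F'$. From these keep the one containing the
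shortlex least word of $L$. As only finitely many $k$ are involved, this is a
first-order condition on regular relations. The union of the chosen cosets is
the required set.
\end{proof}

By Lemma \ref{exits} and equivariance,
\begin{equation}\label{cross}
\begin{gathered}
\text{if $s,s'\in S_{\alpha+}\cup S_{\alpha-}\cup\{1\}$ and
$sg=c_\alpha^ks'$,}\\
\text{then $|k|$ is bounded in terms of the length of $g$.}
\end{gathered}
\end{equation}

\begin{thm}\label{auto}
If $\M$ rejects then $G_\M$ is automatic.
\end{thm}

\begin{proof}
Enlarge the alphabet by $z^{\pm1}$, $t^{\pm1}$, and single letters
representing $z^j$ for $0\leq j\leq12$ and the {\em digits}
$$d_{\beta,j}=\begin{cases}z^j&0\leq j\leq7,\\
z^jc_\beta^{-12}&8\leq j\leq12.\end{cases}$$
A {\em long block} of type $(\alpha,\beta)$ is a word $w_sd_{\beta,j}$ with
$s\in S_{\alpha\beta}$. When $\alpha=\beta$ we also have the {\em short
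blocks} $z^j$, $0\leq j\leq12$. Since $S_{\alpha\beta}c_\beta=S_{\alpha\beta}$,
the blocks of type $(\alpha,\beta)$ represent each right coset of $B_\alpha$
in $H$ exactly once. Consider the words
$$v_0\,t^{\epsilon_1}v_1\cdots t^{\epsilon_n}v_n,$$
where $v_0\in L\,(z^*\cup(z^{-1})^*)$ and $v_m$ is a block of type
$(-\epsilon_m,\epsilon_{m+1})$. We put $\epsilon_{n+1}=-\epsilon_n$, and allow
the short block $z^0$ only in the last position. This language is regular. We
have $t^\epsilon b=\varphi(b)t^\epsilon$ for $b\in B_{-\epsilon}$. By
Britton's Lemma \cite{LS} an element determines the signs $\epsilon_m$, and
then the blocks from right to left. So the language maps bijectively to
$G_\M$.

Call the prefix ending in $t^{\epsilon_n}$ a {\em stem}. Call two words {\em
close} if they fellow travel and their lengths differ by a bounded amount. If
$P$ is a stem and $b\in B_{-\epsilon_n}$ then $\overline Pb$ is represented by
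a unique stem. We claim it is close to $P$, with constants depending only on
$b$. To find it we push $b$ to the left.

First let $b$ be $z^{13}$ or $z^5c_\beta^{12}$. Crossing a stable letter
exchanges these two forms. Both commute with the short blocks they meet, and
$z^{13}$ commutes with every letter of a long block. Also
$$s\,d_{\beta,j}\cdot z^5c_\beta^{12}=z^{13}\cdot s\,d_{\beta,j-8}
\qquad(8\leq j\leq12),$$
so in this case the word $w_s$ is unchanged and only one letter is replaced.
If $j\leq7$ the product is $s'd_{\beta,j+5}$, with $s'=sc_\beta^{12}$ or
$sc_\beta^{24}$, and nothing is carried further. So the word differences stay
bounded, and lengths are unchanged except in the one block, or $v_0$, where
the process stops. There the old and new words are close.

A general $b$ passes through stable letters and short blocks as $b$ or
$\varphi(b)$. If it reaches $v_0$ we are done. At the first long block it
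meets we have $s\,d_{\beta,j}\,b=z^{13k}(sc_\beta^l)d_{\beta,j'}$, with $k,l$
bounded in terms of $b$. Applying the previous case $|k|$ times to the stem
before this block proves the claim.

Now let $n\geq1$; the case $n=0$ is immediate. Multiply on the right by a
generator of $H$, or by a stable letter which creates no pinch. In the second
case $v_n$ must be rewritten as a block of the new type. In both cases
(\ref{cross}) shows that $v_n$ is replaced by $bv_n'$, where $v_n'$ is a block
and $b\in B_{-\epsilon_n}$ has bounded length. The two blocks are close by
(A3), and the two stems are close by the claim. So the normal forms fellow
travel. A multiplication which creates a pinch is the inverse of one which
does not.
\end{proof}

\section{Irrational rotations}

\begin{thm}\label{nonauto}
Let $G$ be a CAT(0) group acting on a directed tree. Suppose an edge $e$ has
stabilizer $B\cong\Z^2$, and identify $B$ with a lattice in $\C$. Suppose
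there is $u\in G$ such that $ue$ starts where $e$ ends, and $u^{-1}bu=\zeta b$
for all $b$ in a finite index subgroup of $B$, where $|\zeta|=1$ and $\zeta$
is not a root of unity. Then $G$ is not automatic.
\end{thm}

We follow a typical normal form backwards from its end. It cannot keep
crossing cosets of $B$, since a finite Markov chain cannot keep track of the
rotation. So it runs alongside a coset of $B$. It can do this in only finitely
many directions, and the rotation does not preserve a finite set. The last
idea comes from \cite{NS,LM}.

\begin{proof}
Suppose that $\{w_g\}$ is an automatic structure with uniqueness.

\subsection*{Step 1: Displacement}
By the Flat Torus Theorem $B$ translates a flat plane $F$, and is undistorted.
Translation length is invariant under $\zeta$, so after scaling we may
identify $F$ with $\C$, with origin $o$. The group $\Lambda=\gp{B,u}$
preserves the circle $\partial F$. It acts on it through a homomorphism $\rho$
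to the unit complex numbers, with $\rho(B)=1$ and $\rho(u)=\zeta^{-1}$. Let
$\beta_\xi$ be the Busemann function of $\xi\in\partial F$. Using normalized
arc length put
$$\delta(g,h)=2\int_{\partial F}\big(\beta_\xi(go)-\beta_\xi(ho)\big)\,\xi\,
d\xi\qquad(g,h\in G).$$
Then $\delta(g,h)+\delta(h,h')=\delta(g,h')$ and
$|\delta(g,h)|=O(d(g,h))$. Also $\delta(1,b)=b$ for $b\in B$, and
$\delta(yg,yh)=\rho(y)\delta(g,h)$ for $y\in\Lambda$.

\subsection*{Step 2: A mean}
Let $U_M=(Bu)^MB$ and $U=\bigcup_{M\geq1}U_M$. For $y\in U_M$ there is a
unique directed edge path $e=e_0,e_1,\dots,e_M=ye$, so the $U_M$ are disjoint.
Write $U_1=\bigsqcup_{g\in A}Bg$ with $A\subset uB$. The set $A$ is finite, of
size $q$ say. Then $U_{M+1}=\bigsqcup_{g\in A}U_Mg$, where the union is
disjoint because $(yg)^{-1}e_M=g^{-1}e$ determines $g$.

For $0<\eta<1$ give $y\in U_M$ the weight $\eta^{|w_y|}$. The total weight is
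finite, as $U_M$ is a finite union of cosets of $B$. Normalize and take an
ultralimit as $\eta\to1$. This gives a finitely additive probability $\mu_M$
on all subsets of $U_M$. A bounded change in $|w_y|$ changes weights by a
factor tending to $1$. So $\mu_M(Sb)=\mu_M(S)$ for $b\in B$, the ratio of the
total weights of $U_{M+1}$ and $U_M$ tends to $q$, and
$\mu_{M+1}(Sg)=\mu_M(S)/q$ for $g\in A$. Let $\mu(S)$ be a Banach limit of
$\mu_M(S\cap U_M)$. Then
\begin{equation}\label{stat}
\mu(Sb)=\mu(S)\quad(b\in B),\qquad
\mu(S)=\frac1q\sum_{g\in A}\mu\{y:yg\in S\}.
\end{equation}
Any finite union of sets $U_M$ is null, and we ignore such sets. We regard
$\mu$ as a Radon measure on the Stone--\v Cech compactification $\beta U$.

\subsection*{Step 3: Segments}
Fix a non-trivial $b\in B$. Take a deterministic automaton accepting the
padded pairs $(w_y,w_{yb})$, whose state records the current word difference.
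Let $v$ be the terminal vertex of $e$, and let $\HH$ be the set of $g\in G$
such that $gv$ is on the same side of $e$ as $v$. The boundary of $\HH$ in the
Cayley graph is a finite union of cosets $Br$. Fix these representatives $r$.

For $y\in U_M$ write $e_i=y_ie$ and $\HH_i=y_i\HH$. These sets are nested,
with $1\notin\HH_1$ and $y\in\HH_M$. For $1\leq i\leq M$ let $\tau_i$ be the
least time from which $w_y$ stays in $\HH_i$. We can choose $y_i$ so that
$w_y(\tau_i)=y_ir$ for one of our representatives $r$. The {\em type} at
$\tau_i$ consists of $r$ and the state of the automaton at that time.

The times $\tau_i$ cut the padded pair into a head, $M-1$ {\em segments},
which may be empty, and a tail. Form a directed graph whose vertices are the
finitely many types, and whose edges are the segments that occur between them
for some $y$. It may have infinitely many edges. The conditions defining the
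cuts are invariant under left translation by $\Lambda$. So any head, path of
segments and tail with matching types fit together to give the decomposition
belonging to some element of $U$.

We count from the end, and say that $\tau_{M-j}$ is at {\em depth} $j$. Let
$s_j$ be the segment starting there, for $j\geq1$, and put
$\theta_j(y)=|w_y|-\tau_{M-j}$. The {\em $j$-ending} of $y$ consists of
$s_j,\dots,s_1$ and the tail. We need two facts.
\begin{itemize}
\item[(P1)] Two $j$-endings which start at the same type have the same
probability.
\item[(P2)] If the strongly connected component of a type has infinitely many
edges, then the set $S$ of elements having that type at depth $j$ is null.
\end{itemize}
For (P1), exchanging the endings is a bijection between subsets of $U_M$ which
changes lengths by a constant. For (P2), there are infinitely many closed
paths at this type with some fixed number $k$ of edges. Inserting $N$ of them
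gives $N$ injections of $S\cap U_M$ into $U_{M+k}$ with disjoint images, each
changing lengths by a constant. So $N\mu_M(S\cap U_M)\leq q^k$ for every $N$.

\subsection*{Step 4: Normal forms stop crossing}
Extend $\theta_j$ continuously to $\beta U$, allowing the value $\infty$.
Where it is finite, the $j$-ending is defined and locally constant. Let
$\Omega$ be the set where every $\theta_j$ is finite. We show that
$\mu(\Omega)=0$.

Any fixed neighborhood of $\HH_i$ lies in $\HH_{i-k}$ for a constant $k$. So
fellow traveling gives $\theta_j(yb^{\pm1})\leq\theta_{j+k}(y)+O(1)$, and
$\Omega$ is invariant under right multiplication by $b$. Write
$y[m]=w_y(|w_y|-m)$, and put
$$\psi_m(y)=\rho(y)^{-1}\delta(y,y[m]),\qquad
\Delta_m(y)=\rho(y)^{-1}\delta\big(y[m],(yb)[m]\big).$$
Each $\psi_m$ is bounded, and the $\Delta_m$ are uniformly bounded. They
extend to $\beta U$. Since $\Delta_m(y)=b+\psi_m(yb)-\psi_m(y)$, we get
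\begin{equation}\label{mean}
\int_\Omega\Delta_m\,d\mu=\mu(\Omega)\,b\qquad\text{for every }m.
\end{equation}

Write $w=w_y$, $w'=w_{yb}$ and $\epsilon=|w'|-|w|$, which is bounded. By
telescoping and fellow traveling,
$$\sum_{m=0}^{N-1}\Delta_m=\rho(y)^{-1}\!\!\sum_{|w|-N<t\leq|w|}\!\!
\Big(\delta\big(w(t),w'(t)\big)+\epsilon\,\delta\big(w(t-1),w(t)\big)\Big)
+O(1).$$
As $\rho(y)^{-1}\rho(y_{M-j})=\zeta^j$, the segment $s_j$ contributes
$\zeta^j\Phi_\epsilon(s_j)$ to the right side, where $\Phi_\epsilon$ is a
function on the edges of our graph. We claim that for each of these finitely
many functions $\Phi$,
\begin{equation}\label{twist}
\frac1N\sum_{j=1}^N\zeta^j\Phi(s_j)\to0\quad\text{almost everywhere on }
\Omega.
\end{equation}

The types at all large depths lie in one strongly connected component
$\mathcal C$, which almost surely has finitely many edges by (P2). There are
countably many choices for $\mathcal C$, for a depth $j_0$ at which the type
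lies in $\mathcal C$, and for the $j_0$-ending. Fix them. Let $J\geq2N$, and
condition also on the type at depth $J$ being a given vertex of $\mathcal C$.
By (P1) the path $s_J,\dots,s_{j_0+1}$ is uniformly distributed among the
paths in $\mathcal C$ of that length with the given ends. By the
Perron--Frobenius theorem, the normalized powers of the adjacency matrix of
$\mathcal C$ approach a periodic sequence exponentially fast. Hence for
$j_0<j,j'\leq N$
$$\mathbb E\big[\Phi(s_j)\overline{\Phi(s_{j'})}\big]=a_j\overline{a_{j'}}
+O\big(\vartheta^{\min(j-j_0,\ j'-j_0,\ |j-j'|)}\big),$$
uniformly in $J$, where $\vartheta<1$ and $(a_j)$ is periodic with the period
of $\mathcal C$. Since $\zeta$ is not a root of unity, the partial sums of
$\zeta^ja_j$ are bounded. Letting $J\to\infty$, the average in (\ref{twist})
has mean square $O(1/N)$ on the part of $\Omega$ we have fixed. By the
Borel--Cantelli lemma it tends to zero almost surely along the squares. Its
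terms are bounded, so (\ref{twist}) follows.

The last $N$ letters of $w$ meet $O(N)$ segments, and at almost every point of
$\Omega$ the segments have bounded length. So $\frac1N\sum_{m<N}\Delta_m\to0$
almost everywhere on $\Omega$. Bounded convergence and (\ref{mean}) give
$\mu(\Omega)=0$.

\subsection*{Step 5: Normal forms run alongside $B$}
By Step 4 we can fix $j$ such that $\mu\{\theta_j\leq T\}<1/8$ for all $T$.
There is $a\in B$ with $aue\neq ue$, since otherwise $\zeta B\subset B$ and
$\zeta$ would be a root of unity. The sets $u\HH$ and $au\HH$ are disjoint. By
(\ref{stat}), for a set of $y\in U$ of measure at least $3/4$ there is $g\in
A^{j+1}$ with $\theta_j(yg)>T$ and $\theta_j(yag)>T$. Then the last $T$ steps
of $w_{yg}$ lie in $yu\HH$, and those of $w_{yag}$ lie in $yau\HH$.

The last $T$ steps of $w_y$ are uniformly close to both of these sets, and so
to the boundary of $yu\HH$. Since $u$ commensurates $B$, they lie within some
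distance $R$ of $yB$, where $R$ does not depend on $T$ or $y$. Call an element
of $U$ with this last property {\em $T$-flat}. By (\ref{stat}) again, for all
$k$ and $T$ there are $y\in U$ and $g\in A^k$ such that $y$ and $yg$ are both
$T$-flat.

\subsection*{Step 6: Directions}
Fix a state of the word acceptor which occurs in an accepting run, and $h\in
G$ of length at most $R$. Consider the non-empty words $w$ which label loops
at this state and satisfy $h\overline wh^{-1}\in B$. Their values commute in
$G$. By uniqueness of representatives the values are non-trivial and the words
themselves commute, so any two have a common power. Thus the elements
$h\overline wh^{-1}$ lie on one real line through $0$ in $\C$. Varying the
state and $h$ gives a finite set $\mathcal L$ of lines.

Given $k$, take $T$ large and $y,g$ as at the end of Step 5. For $m\leq T$
write
$$y[m]=y\,b_mh_m,\qquad(yg)[m]=yg\,b_m'h_m',$$
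with $b_m,b'_m\in B$ and $h_m,h'_m$ of length at most $R$. The elements
$y[m]^{-1}(yg)[m]$ have length bounded independently of $T$. So there are
$m<m'$ at which these elements agree, as do $h_m$, $h'_m$ and the acceptor
states on both paths. Then $b_mb_{m'}^{-1}$ and $b'_m(b'_{m'})^{-1}$ are
non-zero vectors on lines of $\mathcal L$, and conjugation by $g$ takes the
first to the second. The second is therefore $\zeta^k$ times the first.

So for every $k$, multiplication by $\zeta^k$ takes some line of $\mathcal L$
to a line of $\mathcal L$. As $\mathcal L$ is finite, some non-zero power of
$\zeta$ is real. This is a contradiction.
\end{proof}

\section{Undecidability}

\begin{proof}[Proof of Theorem \ref{main}]
We built $K_\M$ in Section \ref{hnn}, and (1) is Theorem \ref{auto}. Suppose
$\M$ accepts. By Theorem \ref{machine} there are $\gamma\in\Gamma$ and $m>0$
with $\gamma^{-1}c_-^m\gamma=c_+^{-m}$. Put $u=t\gamma$. In the Bass--Serre
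tree of $G_\M$ the edge $e$ from $H$ to $tH$ has stabilizer $B_+$, and $ue$
starts at $tH$. For $b\in mB_+$ we have
$$u^{-1}bu=\gamma^{-1}\varphi(b)\gamma=\overline{\varphi(b)}
=\tfrac{5-12i}{13}\,b.$$
The only roots of unity in $\mathbb Q(i)$ are $\pm1,\pm i$, so Theorem
\ref{nonauto} gives (2).
\end{proof}

\begin{cor}\label{undec}
There is no algorithm which, given a compact non-positively curved piecewise
Euclidean 3-complex, decides whether its fundamental group is automatic.
\end{cor}

\begin{proof}
The set of $\M$ for which $G_\M$ is automatic separates the machines that
reject from those that accept. So it is not recursive.
\end{proof}

\begin{cor}\label{indep}
Let $\mathcal S$ be a recursively enumerable set of finite presentations of
non-automatic groups. Then some $G_\M$ is not automatic and has no
presentation in $\mathcal S$. In particular, if ZFC is arithmetically sound,
there is a finite presentation of a CAT(0) group whose automaticity is
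independent of ZFC.
\end{cor}

\begin{proof}
The finite presentations of automatic groups are recursively enumerable
\cite[Chapter 5]{Epstein}. So is the closure of $\mathcal S$ under Tietze
transformations. If this closure contained all the non-automatic $G_\M$, then
running the two enumerations together would decide whether $G_\M$ is
automatic. For the last statement let $\mathcal S$ consist of the
presentations which ZFC proves to define non-automatic groups.
\end{proof}

\end{document}
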